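\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Weak coherence and 3D enstrophy cascade]
{3D enstrophy cascade under weak coherence of the vorticity direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dascaliuc and Gruji\'c derived an enstrophy cascade in physical scales of 3D Navier--Stokes flows from three assumptions: $\frac12$-H\"older coherence of the vorticity direction, a small Kraichnan scale, and a localization and modulation condition. We prove the cascade with no localization or modulation, for \emph{any modulus of continuity} of the direction, under an explicit bound on the Kraichnan scale. With a non-explicit bound, continuity is not needed either. It suffices that at each instant the intense vorticity lie locally in a double cone of fixed, arbitrarily wide opening, whose axis may depend on time in any way. We show that the same condition rules out singularities of suitable weak solutions.
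\end{abstract}

\maketitle

\section{Introduction}

Let $u$ solve the 3D Navier--Stokes equations (NSE) with unit viscosity and no force. Its vorticity $\omega=\curl u$ obeys
\begin{equation}\label{vort}
\partial_t\omega+(u\cdot\nabla)\omega-\Delta\omega=(\omega\cdot\nabla)u .
\end{equation}
An \emph{enstrophy cascade} means that, over a range of scales $R$, the mean flux of enstrophy into balls of radius $R$ is positive and comparable to one fixed dissipation rate. The obstacle in 3D is the vortex-stretching term on the right, which can create enstrophy inside a ball without any flux.

\medskip

Constantin and Fefferman \cite{CF} showed that this term is depleted when the direction $\xi=\omega/|\omega|$ is coherent: Lipschitz continuity of $\xi$ in the region $\{|\omega|>M\}$ prevents blow-up. Beir\~ao da Veiga and Berselli \cite{BB} lowered the requirement to $\frac12$-H\"older continuity, and Gruji\'c \cite{Gr09} localized their result. The problem of smaller exponents is discussed in \cite{BdV}, and a small-angle criterion is given in \cite{Be}. Giga and Miura \cite{GM} allowed any modulus of continuity, but for Type I solutions only. More recently, Lei, Ren and Tian \cite{LRT} proved regularity when the intense vorticity stays in one \emph{fixed} double cone. They also treated directions which, at equal times, stay uniformly away from being orthogonal. They impose that condition wherever $\omega\ne0$, and point out that their method does not allow it to be restricted to $\{|\omega|>M\}$.

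\medskip

Dascaliuc and Gruji\'c \cite{DG} brought coherence into the theory of cascades in physical scales that they had begun in \cite{DG1}. They obtained the 3D enstrophy cascade on a ball of radius $R_0$ over a time interval $(0,T)$ from three assumptions. The first is $\frac12$-H\"older coherence. The second is that a Kraichnan-type scale $\sigma_0$ is small compared with $R_0$. The third has two parts: the space-time integral of the local enstrophy is small (\emph{localization}), and the local enstrophy never exceeds twice its value at time $T$ (\emph{modulation}). Leitmeyer \cite{Le} replaced localization by a Morrey-type smallness condition, keeping modulation and the exponent $\frac12$. His is the strongest version we know of.

\medskip

Here we dispense with both parts of the third assumption, and with the H\"older exponent. Theorem \ref{main} gives the cascade for an arbitrary modulus of coherence, in any spatial domain, when $\sigma_0$ is small compared with $R_0$ and with an explicit length determined by the modulus and the a priori bounds. Its conclusion is also sharper: on average over a cover, each local flux equals the local dissipation rate up to a small relative error. For $\frac12$-H\"older coherence throughout the ball used in \cite{DG}, the condition $\sigma_0\ll R_0$ suffices by itself (Corollary \ref{holder}; Remark \ref{compare} compares the hypotheses exactly). Theorem \ref{conecascade} replaces continuity by a double cone condition with a moving axis.

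\medskip

These results need a regularity theorem that was not available. Theorem \ref{reg} states that a suitable weak solution is regular if
\[
|\omega(x,t)|\le A\,|\omega(x,t)\cdot e(t)|+M
\]
for constants $A,M$ and \emph{arbitrary} unit vectors $e(t)$. For pressures in $L^{5/3}$, which includes Leray's solutions, this contains both criteria of \cite{LRT} and removes the restriction mentioned above. In particular, for such solutions uniform continuity of $\xi$ in $\{|\omega|>M\}$ prevents blow-up without a Type I assumption.

\medskip

We take from \cite{LRT} the observation that reversing $\omega$ in one half of a double cone gives an almost solenoidal field, whose flux controls a critical norm of $\omega$. There the error coming from weak vorticity is handled by an evolution equation for the flux, which requires a fixed axis. We instead bound the error at each instant, by a new a priori estimate on level sets of the vorticity (Lemma \ref{level}). The flux is then shown to be small at small scales, again at a single instant, by unique continuation. The explicit results rest on a pointwise bound for the vortex-stretching term.

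\medskip

Section 2 fixes the averaging procedure. Section 3 treats the vorticity flux and regularity, and Section 4 the vortex-stretching term. Section 5 contains the cascade and locality theorems, with examples.

\section{Ensemble averages}

We use the averages of \cite{DG1,DG} in the formulation of \cite{Le}. Fix the integral scale $R_0$, a time $T$, and constants $C_0\ge1$ and $\frac12<\rho<1$. A \emph{cut-off at scale $R\le R_0$} is a function $\psi\in C_c^\infty(B(0,2R_0))$ with
\begin{equation}\label{cut}
0\le\psi\le1,\qquad |\nabla\psi|\le \frac{C_0}{R}\psi^\rho,\qquad |\Delta\psi|\le\frac{C_0}{R^2}\psi^{2\rho-1}.
\end{equation}
Fix a cut-off $\psi_0$ at scale $R_0$, equal to $1$ on $B(0,R_0)$. Fix also a smooth $\eta:[0,T]\to[0,1]$ with $\eta=0$ on $[0,T/3]$, $\eta=1$ on $[2T/3,T]$ and $|\eta'|\le C_0\eta^\rho/T$.

\medskip

A \emph{$(K_1,K_2)$-cover at scale $R$} is a family $\psi_1,\dots,\psi_n$ of cut-offs at scale $R$ such that
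\[
(R_0/R)^3\le n\le K_1(R_0/R)^3,\qquad \psi_i\le\psi_0\le\sum_{j=1}^n\psi_j,
\]
and at most $K_2$ of the $\psi_i$ are nonzero at any point. In the physical interpretation, $\psi_i$ localizes to a ball of radius $R$ and its gradient points inward. Put $\phi_i=\eta\psi_i$ for $0\le i\le n$. For a density $f$, set
\[
\langle F\rangle_R=\frac1n\sum_{i=1}^n\frac1{TR^3}\iint f\phi_i\,dx\,dt,\qquad
F_0=\frac1{TR_0^3}\iint f\phi_0\,dx\,dt .
\]
If $f\ge0$, the definition gives
\begin{equation}\label{kstar}
K_*^{-1}F_0\le\langle F\rangle_R\le K_*F_0,\qquad K_*=\max\{K_1,K_2\}.
\end{equation}
The same holds for spatial integrals at a fixed time. The upper bound persists when all cut-offs are raised to the power $2\rho-1$. No other property of covers is used below.

\section{Vorticity flux and local regularity}

For $z=(x,t)$ let $Q(z,r)=B(x,r)\times(t-r^2,t)$. We write $y=(y_h,y_3)$ for vectors in $\R^3$. The letter $C$ denotes absolute constants, and $C_A$ constants depending only on $A$. We work with suitable weak solutions $(u,p)$ in a cylinder $\Omega\times(t_1,t_2)$, in the sense of \cite{CKN,Lin}. By their \emph{energy} we mean
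\[
\E=\operatorname*{ess\,sup}_{t}\int_\Omega|u|^2\,dx+\int_{t_1}^{t_2}\!\!\int_\Omega\bigl(|\nabla u|^2+|u|^{10/3}+|p|^{5/3}\bigr)\,dx\,dt,
\]
which is assumed finite whenever it appears. The solutions constructed by Leray on $\R^3$ are suitable, with $\E\le C(\|u_0\|_2^2+\|u_0\|_2^{10/3})$. A point $z\in\Omega\times(t_1,t_2]$ is \emph{regular} if $u$ is bounded in some $Q(z,r)$. Set
\[
X_u(z,r)=\frac1{r^2}\int_{Q(z,r)}|u|^3,\qquad X_p(z,r)=\frac1{r^2}\int_{Q(z,r)}|p|^{3/2},\qquad X=X_u+X_p .
\]
We use the following known facts. For (F1)--(F4) see \cite{CKN,Lin,LS,ESS,Se}. Fact (F5) is \cite[Theorem 4.1]{ESS}; see also \cite{EF}.

\begin{itemize}
\item[(F1)] There is $\varepsilon_0>0$ such that, if $X(z,r)\le\varepsilon_0$, then for every $k\ge0$ the function $\nabla^ku$ is continuous and bounded by $C_kr^{-1-k}$ on $\overline{Q(z,r/2)}$.
\item[(F2)] For $0<\theta\le1$ we have $X_p(z,\theta r)\le C\theta X_p(z,r)+C\theta^{-2}X_u(z,r)$. Moreover,
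\[
\operatorname*{ess\,sup}_{t-r^2/4<t'<t}\int_{B(x,r/2)}|u(\cdot,t')|^2+\int_{Q(z,r/2)}|\nabla u|^2\le Cr\,(1+X(z,r)).
\]
\item[(F3)] The singular set is relatively closed in $\Omega\times(t_1,t_2]$ and has zero one-dimensional parabolic Hausdorff measure. Off this set all $\nabla^ku$ are continuous.
\item[(F4)] A sequence of suitable weak solutions with $X(0,1)$ bounded has a subsequence that converges in $Q(0,7/8)$ to a suitable weak solution. The velocities converge in $L^3$ and the pressures weakly in $L^{3/2}$.
\item[(F5)] Let $w,\nabla w,\nabla^2w,\partial_tw\in L^2(B(0,r)\times(-\tau,0))$ and $|\partial_tw-\Delta w|\le c(|w|+|\nabla w|)$ there. If $|w(x,t)|\le c_k(|x|+|t|^{1/2})^k$ for all $k$, then $w(\cdot,0)=0$ in $B(0,r)$.
\end{itemize}

We also need a local Biot--Savart law. Fix a radial $\chi\in C_c^\infty(B(0,1))$ with $\chi\ge0$ and $\int\chi=1$, and write $\chi_r=r^{-3}\chi(\cdot/r)$. The function $\chi_{1/2}-\chi$ is radial with mean zero, so its Newtonian potential $\Theta$ belongs to $C_c^\infty(B(0,1))$. With $\Theta_r=r^{-3}\Theta(\cdot/r)$ we have $\chi_{r/2}-\chi_r=-r^2\Delta\Theta_r$. Since $-\Delta u=\curl\omega$,
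\begin{equation}\label{BS}
u=\chi_{r_0}*u+\sum_{r=r_0,\,r_0/2,\dots}r^2\curl(\Theta_r*\omega).
\end{equation}
This holds, and can be differentiated termwise, at any $y$ such that $u$ is smooth in $B(y,r_0)$.

\medskip

Our first estimate needs no geometric assumption. Time-averaged bounds on the area of level sets of the vorticity go back to Constantin \cite{Co}. The point here is uniformity in time.

\begin{lem}\label{level}
Let $0<\tau\le\ell\le1$. Let $(u,p)$ be suitable in $B(x,2\ell)\times(t-\tau^2,t)$, with energy at most $\E$, and regular on $B(x,2\ell)\times\{t\}$. Let $e$ be a unit vector, $f=\omega(\cdot,t)\cdot e$ and $M>0$. Then
\[
\int_{B(x,\ell)\cap\{|f|<M\}}|\nabla f|\,dy\le C\mathcal L,\qquad \mathcal L=(1+M)\bigl(\ell^3\tau^{-7/6}+\E\tau^{1/6}\bigr).
\]
\end{lem}

\begin{proof}
First let $q$ be a cube of side $r\le1$ on which $|\nabla^{12}f|\le Cr^{-14}$. Take a segment that crosses $q$ parallel to an edge. Cut it into at most $1+M^{-1/12}r^{-1/6}$ equal intervals of length $h\le(Mr^{14})^{1/12}$. On each interval $I$, the Taylor polynomial $P$ of degree $11$ satisfies $|f-P|+h|f'-P'|\le CM$. As $P$ has at most $11$ intervals of monotonicity,
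\[
\int_{I\cap\{|f|<M\}}|f'|\le CM+\int_{I\cap\{|P|\le CM\}}|P'|\le CM .
\]
Summing over the intervals, and integrating over the segments in all three directions, gives
\begin{equation}\label{cube}
\int_{q\cap\{|f|<M\}}|\nabla f|\le C\bigl(Mr^2+M^{11/12}r^{11/6}\bigr)\le C(1+M)r^{11/6}.
\end{equation}

Now consider nested dyadic cubes of sides $r_j=2^{-j}\tau/4$, $j\ge0$, that meet $B(x,\ell)$. Call a cube of side $r_j$ and center $y$ \emph{good} if $X((y,t),2r_j)\le\varepsilon_0$, and \emph{bad} otherwise. By (F1), the bound \eqref{cube} holds on good cubes. For a bad cube, H\"older's inequality shows that the integral of $|u|^{10/3}+|p|^{5/3}$ over $Q((y,t),2r_j)$ is at least $r_j^{5/3}/C$. For fixed $j$ these cylinders have bounded overlap, so there are at most $C\E r_j^{-5/3}$ bad cubes of side $r_j$. Their total volume tends to zero. Hence almost every point of $B(x,\ell)$ lies in a good cube that either has side $r_0$ or has a bad parent. The integral in question is therefore at most
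\[
C(1+M)\Bigl((\ell/\tau)^3\tau^{11/6}+\E\sum_{j\ge0}r_j^{11/6-5/3}\Bigr)\le C\mathcal L .\qedhere
\]
\end{proof}

Part (i) of the next lemma adapts the flux argument of \cite{LRT}. Part (ii) expresses the fact that balls placed at different scales in a plane transversal to the vorticity are crossed by different vortex lines. A related flux obstruction, for vorticity in a single cone, appears in \cite{Gr26}.

\begin{lem}\label{flux}
In the setting of Lemma \ref{level}, suppose that $|\omega|\le A|\omega\cdot e|+M$ on $B(x,\ell)\times\{t\}$, where $A\ge1$. Put $G=\ell^{-1}\int_{B(x,\ell)}|\omega(\cdot,t)|+\mathcal L$. Then, at time $t$:
\begin{itemize}
\item[(i)] $\int_{B(x,s)}|\omega|\le C_AG\,s$ for $0<s\le\ell$;
\item[(ii)] if $e'\perp e$ is a unit vector, $a_j=2^{-j}\ell/8$ and $B_j=B(x+3a_je',a_j/(2A))$, then
\[
\sum_{j\ge0}\frac1{a_j}\int_{B_j}|\omega|\le C_AG .
\]
\end{itemize}
\end{lem}

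\begin{proof}
Take $x=0$, $e=e_3$ and $e'=e_1$. Let $w=h(\omega_3)\omega$, where $h(s)=\max\{-1,\min\{1,s/M\}\}$. This field is Lipschitz, and
\begin{equation}\label{w}
w_3\ge0,\qquad |w|\le Aw_3+M,\qquad|\omega|\le Aw_3+2AM .
\end{equation}
Also $\dv w=h'(\omega_3)\,\omega\cdot\nabla\omega_3$, so $|\dv w|\le2A|\nabla\omega_3|\mathbf 1_{\{|\omega_3|<M\}}$ almost everywhere. Lemma \ref{level} gives $\int_{B(0,\ell)}|\dv w|\le C_AG$. Take $\zeta\in C_c^\infty(B(0,\ell))$ with $0\le\zeta\le1$, $\zeta=1$ on $B(0,\ell/2)$ and $|\nabla\zeta|\le C/\ell$. For every height $b$,
\begin{equation}\label{slice}
\int_{B(0,\ell/2)\cap\{y_3=b\}}w_3\,dy_h\le\int_{\{y_3<b\}}\dv(\zeta w)\,dy\le C_AG .
\end{equation}
Integrate over $|b|<s$, and use \eqref{w} and $M\ell^2\le\mathcal L$. This proves (i) for $s\le\ell/2$. For larger $s$ it is trivial.

For (ii), consider the solids
\[
\Sigma_j=\{y:\ |y_h-(3a_j,0)|+A|y_3|<a_j\}.
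\]
They are disjoint, and $B_j\subset\Sigma_j\subset B(0,\ell/2)$. On the upper and lower parts of $\partial\Sigma_j$ the outer normal is a positive multiple of $(\nu,A)$ and of $(\nu,-A)$ respectively, with $|\nu|=1$. By \eqref{w}, $w\cdot(\nu,A)\ge-M$ and $w\cdot(\nu,-A)\le M$. The divergence theorem between the heights $0$ and $b$ thus gives, for either sign of $b$,
\[
\int_{\Sigma_j\cap\{y_3=b\}}w_3\le\int_{\Sigma_j\cap\{y_3=0\}}w_3+\int_{\Sigma_j}|\dv w|+CMa_j^2 .
\]
By \eqref{w}, $a_j^{-1}\int_{\Sigma_j}|\omega|$ is at most $C_A$ times the right-hand side. Sum over $j$ and use \eqref{slice} with $b=0$.
\end{proof}

To control $G$ we use a local form of the $L^1$ bound of \cite{Co}. In the setting of Lemma \ref{level}, suppose that all of $B(x,2\ell)\times(t-\tau^2,t]$ is regular. Then
\begin{equation}\label{L1}
\int_{B(x,\ell)}|\omega(\cdot,t)|\le C\bigl(\E+\E^{1/2}\ell^{3/2}\tau^{-1}\bigr).
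\end{equation}
Indeed, \eqref{vort} gives $(\partial_t+u\cdot\nabla-\Delta)|\omega|\le|\nabla u||\omega|$ in distributions. Testing with a standard cut-off of the cylinder bounds the left side of \eqref{L1} by $C\iint|\omega|(\tau^{-2}+\ell^{-1}|u|+|\nabla u|)$. The Cauchy--Schwarz inequality and $\tau\le\ell$ then give \eqref{L1}.

\medskip

The passage from a critical Morrey bound to a bound on $X$ is a familiar iteration (cf. \cite{Se,LRT}). We include it because we need uniform constants.

\begin{lem}\label{typeI}
Let $(u,p)$ be suitable, with energy at most $\E$, and regular in the open cylinder $Q(z,3r_0)$. Suppose that $\int_{B(y,s)}|\omega(\cdot,t')|\le\Gamma s$ for all $(y,t')\in Q(z,r_0)$ and $s\le2r_0$, where $\Gamma>0$. Then there is $r_1=r_1(\E,\Gamma,r_0)>0$ such that
\[
X(z,r)\le C(\Gamma^{6/5}+\Gamma^{12})\qquad\text{for }r\le r_1 .
\]
\end{lem}

\begin{proof}
Let $z=(x,t)$ and $r\le r'=\min\{r_0,\Gamma\E^{-1/2}r_0^{3/2}\}$. By \eqref{BS}, in $Q(z,r)$,
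\[
|u|\le C\Gamma/r+C\sum_{s=r_0,\,r_0/2,\dots}g_s,\qquad g_s(y)=s^{-2}\int_{B(y,s)}|\omega|\le\Gamma/s .
\]
The terms with $s>r$ add up to at most $C\Gamma/r$. For $s\le r$ we have $\int_{B(x,r)}g_s\le Cs\Gamma r$, and so $\|g_s\|_{L^{12/7}(B(x,r))}\le C\Gamma s^{1/6}r^{7/12}$. Hence $\|u\|_{L^{12/7}(B(x,r))}\le C\Gamma r^{3/4}$ at each time. The interpolation $\|u\|_3^3\le\|u\|_{12/7}^{6/5}\|u\|_6^{9/5}$, Sobolev's inequality and (F2) now yield
\[
X_u(z,r/2)\le C\Gamma^{6/5}(1+X(z,r))^{9/10}.
\]
By (F2) again, for $\theta\le\frac12$,
\[
X(z,\theta r)\le C\theta X(z,r)+C\theta^{-2}\Gamma^{6/5}(1+X(z,r))^{9/10}.
\]
Fix a small absolute $\theta$. Young's inequality gives $X(z,\theta r)\le\frac12X(z,r)+C(\Gamma^{6/5}+\Gamma^{12})$. Since $X(z,r')$ is bounded in terms of $\E$ and $r'$, iteration proves the lemma.
\end{proof}

The next lemma spreads smallness of the vorticity within one time slice.

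\begin{lem}\label{spread}
Let $X_0,\Gamma,\epsilon>0$, and let $B'\subset B(0,1/2)$ be a ball. There is $\epsilon'>0$ with the following property. Let $(u,p)$ be suitable in $Q(0,1)$ and regular on $B(0,1)\times\{0\}$, with $X(0,1)\le X_0$. Suppose that $\int_{B(y,s)}|\omega(\cdot,0)|\le\Gamma s$ whenever $B(y,s)\subset B(0,1)$. Then
\[
\int_{B'}|\omega(\cdot,0)|\le\epsilon'\quad\Longrightarrow\quad\int_{B(0,1/2)}|\omega(\cdot,0)|\le\epsilon .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $(u_n,p_n)$ with $\epsilon'=1/n$. Pass to a limit $(u,p)$ by (F4). Let $S$ be the set of $y\in B(0,3/4)$ such that $(y,0)$ is singular for $u$. By (F3), $S$ is relatively closed and has zero length. So $O=B(0,3/4)\setminus S$ is open and connected.

Let $z\in O\times\{0\}$. Then $\lim_nX_{u_n}(z,r)$ is at most a constant times $r^3$ for small $r$. Iterating the pressure estimate in (F2), we find that $\limsup_nX_{p_n}(z,r)\to0$ as $r\to0$. Thus (F1) applies to $u_n$ in one fixed cylinder $Q(z,r)$ for all large $n$. It bounds the spatial derivatives of $u_n$, and \eqref{vort} then bounds $\partial_t\omega_n$. It follows that $\omega_n(\cdot,0)\to\omega(\cdot,0)$ locally uniformly in $O$. In particular $\omega(\cdot,0)=0$ in $B'\cap O$.

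Suppose that $\omega(\cdot,0)$ vanishes near some $y\in O$. Near $(y,0)$, equation \eqref{vort} gives $|\partial_t\nabla^k\omega|\le c_k\sum_{j\le k+2}|\nabla^j\omega|$ for all $k$. Repeated integration in time shows that $\omega$ vanishes to infinite order at $(y,0)$. By (F5), $\omega(\cdot,0)$ vanishes in every ball centered at $y$ with closure in $O$. Since $O$ is connected, $\omega(\cdot,0)=0$ in $O$.

Finally, cover $S\cap\overline{B(0,1/2)}$ by finitely many open balls in $B(0,1)$ whose radii add up to less than $\epsilon/(2\Gamma)$. Their contribution to $\int|\omega_n(\cdot,0)|$ is below $\epsilon/2$ for every $n$. On the rest of $\overline{B(0,1/2)}$, $\omega_n(\cdot,0)\to0$ uniformly. This is a contradiction.
\end{proof}

Lemma \ref{spread} says that every scale at which the vorticity is not small uses up a definite part of the finite sum in Lemma \ref{flux}(ii). Summing such lower bounds over scales at one instant is in the spirit of \cite{Ta}, where the bounded quantity is the $L^3$ norm of the velocity.

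\begin{thm}\label{reg}
Let $(u,p)$ be a suitable weak solution in $Q(0,1)$ with energy at most $\E$, and let $A\ge1$, $M>0$. Suppose that for each $t\in(-1,0)$ there is a unit vector $e(t)$ such that
\begin{equation}\label{cone}
|\omega|\le A\,|\omega\cdot e(t)|+M
\end{equation}
at the regular points of $B(0,1)\times\{t\}$. Then every point of $B(0,1)\times(-1,0]$ is regular, and $|\nabla u(0,0)|$ is bounded by a constant depending only on $\E$, $A$ and $M$.
\end{thm}

\begin{proof}
Assume first that the open cylinder $Q(0,1)$ is regular. All quantities chosen below depend only on $\E,A,M$. Apply \eqref{L1} and Lemma \ref{flux} with $\ell=\tau=\frac14$. We obtain $\Gamma$ such that, for $|x|\le\frac12$ and $-\frac12\le t<0$,
\begin{equation}\label{both}
\int_{B(x,s)}|\omega(\cdot,t)|\le\Gamma s\quad(s\le\tfrac14),\qquad\sum_j\frac1{a_j}\int_{B_j}|\omega(\cdot,t)|\le\Gamma .
\end{equation}
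Here $a_j=2^{-j-5}$, and the balls $B_j$ depend on $(x,t)$. Lemma \ref{typeI} with $r_0=\frac18$ gives $X_0$ and $r_1$ such that $X(z,r)\le X_0$ for $r\le r_1$ and $z\in Q(0,\frac14)$.

Let $\epsilon>0$, to be fixed shortly. Take $\epsilon'$ from Lemma \ref{spread} for $B'=B(\frac38e_1,\frac1{16A})$. Let $J$ be an integer so large that $8a_J\le r_1$ and $\Gamma/J\le\epsilon'$. Given $z=(x,t)\in Q(0,\frac14)$, the second bound in \eqref{both} provides $j\in[J,2J]$ with $\int_{B_j}|\omega(\cdot,t)|\le\epsilon'a_j$. Rescale $Q(z,8a_j)$ to $Q(0,1)$, and rotate so that $B_j$ becomes $B'$. The quantities $X$ and $s^{-1}\int_{B(y,s)}|\omega|$ are invariant under the NSE scaling, so Lemma \ref{spread} gives
\[
\int_{B(x,4a_j)}|\omega(\cdot,t)|\le8a_j\epsilon .
\]
Now apply Lemma \ref{flux}(i) again, with $\ell=\tau=4a_j$. If $J$ is large enough, then $\mathcal L\le\epsilon$ and $G\le3\epsilon$. Therefore
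\[
\int_{B(x,s)}|\omega(\cdot,t)|\le C_A\epsilon s\qquad\text{for all }(x,t)\in Q(0,\tfrac14),\ s\le4a_{2J}.
\]
Apply Lemma \ref{typeI} at the origin, with $r_0=2a_{2J}$ and with $C_A\epsilon$ in place of $\Gamma$. If $\epsilon$ was chosen small in terms of $A$, we get $X(0,r)\le\varepsilon_0$ for some $r=r(\E,A,M)$. By (F1), the origin is regular and $|\nabla u(0,0)|\le Cr^{-2}$.

In general, suppose that $(x_0,t_0)\in B(0,1)\times(-1,0]$ is singular. As in \cite{LRT}, we pass to an earliest singular point. By (F3) there are $a\in(|x_0|,1)$ and $t_1\in(-1,t_0)$ such that no singular point has $|x|=a$ or $t=t_1$. The singular points in $\overline{B(0,a)}\times[t_1,0]$ form a nonempty compact set. Let $z_*$ be one with the least time. For small $r$ the open cylinder $Q(z_*,r)$ is regular. The first part of the proof, rescaled, shows that $z_*$ is regular, a contradiction. So there are no singular points, and the first part applies to $u$ itself.
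\end{proof}

\begin{obs}\label{pairs}
Suppose that $|\xi(x,t)\times\xi(y,t)|\le\theta<1$ for all regular points $x,y$ of a ball at which $|\omega(\cdot,t)|>M$. Then \eqref{cone} holds in that ball with $A=(1-\theta^2)^{-1/2}$: take for $e(t)$ the direction at any one such point. So Theorem \ref{reg} covers every modulus of continuity, and in particular every positive H\"older exponent.
\end{obs}

\section{Pointwise depletion of the vortex-stretching term}

A \emph{modulus} is a nondecreasing function $\mu:[0,\infty)\to[0,1]$ with $\mu(0+)=0$. Define
\[
\mu^*(s)=\sum_{j\ge0}\min\{\mu(2^{-j}s),2^{-j}\}.
\]
Then $\mu\le\mu^*\le2$, and $\mu^*(0+)=0$ by dominated convergence. So for every $\delta>0$ there is $L>0$ such that
\begin{equation}\label{dL}
\mu^*(s)\le\delta+s/L\qquad\text{for all }s>0 .
\end{equation}
The following estimate concerns a single instant, which is why no modulation assumption will be needed. The splitting of scales at a point-dependent radius follows Hedberg \cite{He}.

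\begin{prop}\label{point}
Assume \eqref{dL} with $0<\delta\le\frac14$. Let $u$ be smooth and divergence-free in $B=B(x,L/4)$, and let $H=\{y\in B:|\nabla u(y)|>M,\ \omega(y)\ne0\}$. Suppose that
\begin{itemize}
\item[(a)] $|\xi(y)\times\xi(y')|\le\mu(|y-y'|)$ for $y,y'\in H$;
\item[(b)] $\int_{B(x,s)}|\omega|\le\Gamma s$ for $s\le L/4$;
\item[(c)] $L^{-3/2}\|u-U\|_{L^2(B)}+ML\le V$ for some constant vector $U$.
\end{itemize}
Then, for $0<s_0\le L/20$,
\[
|(\omega\cdot\nabla)u\cdot\omega|(x)\le C(\delta\Gamma+Vs_0)\,m^2,
\]
where
\[
m=\frac{|\omega(x)|}{s_0}+\sup_{r\le s_0}\frac1{|B(x,r)|}\int_{B(x,r)}|\nabla\omega| .
\]
\end{prop}

\begin{proof}
If $x\notin H$, the left side is at most $M|\omega(x)|^2\le Ms_0^2m^2\le Vs_0m^2$. So let $x\in H$, and take $x=0$ and $\xi(0)=e_3$. The left side is then $|\partial_3u_3(0)||\omega(0)|^2$. Put $L_1=L/20$. Differentiating the third component of \eqref{BS} gives
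\begin{equation}\label{alpha}
|\partial_3u_3(0)|\le CV/L+\sum_{r=L_1,\,L_1/2,\dots}|\alpha_r|,\qquad\alpha_r=\int k_r\cdot\omega_h .
\end{equation}
Here $k_r$ is smooth, compactly supported in $B(0,r)$, and $|k_r|+r|\nabla k_r|\le Cr^{-3}$. Note that $|\omega|\le2M$ off $H$, and that $M\le V/L$.

\medskip

\noindent\emph{Step 1: approximate vortex lines.} On $H$ we have $|\xi_h|\le\mu(L/4)\le\frac12$. So the slope $b=\omega_h/\omega_3$ satisfies $b(0)=0$ and
\[
|b(y)-b(y')|\le\tfrac43|\xi(y)\times\xi(y')|\le2\delta+2|y-y'|/L\qquad(y,y'\in H).
\]
For $i=1,2$, the function $y\mapsto\inf_{y'\in H}(b_i(y')+2|y-y'|/L)$ is $(2/L)$-Lipschitz on $\R^3$, and differs from $b_i$ by at most $2\delta$ on $H$. Mollify at a small scale and subtract the value at $0$. This gives a smooth $a:\R^3\to\R^2$ with $a(0)=0$, $|\nabla a|\le3/L$, and $|a-b|\le C\delta$ on $H$. Hence, in $B$,
\begin{equation}\label{a}
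|a|\le\tfrac34,\qquad|\omega_h-a\omega_3|\le C(\delta|\omega|+M).
\end{equation}

\noindent\emph{Step 2: transport along these lines.} We claim that, for $r\le L_1$ and $f\in C_c^\infty(B(0,r))$,
\begin{equation}\label{transport}
\Bigl|\int\omega_3f\Bigr|\le CrL\|\nabla f\|_\infty(\delta\Gamma+Vr).
\end{equation}
Solve $\partial_3g+a\cdot\nabla_hg=f$ with $g=0$ for $y_3\le-r$. In the slab $-r\le y_3\le2L_1$, the flow maps of $a$ between horizontal planes have Lipschitz constants at most $e^{9/20}<2$. So $|\nabla_hg|\le4r\|\nabla f\|_\infty$ there, and each horizontal section of the support of $g$ has diameter at most $Cr$. The part of the support in the slab thus has volume at most $Cr^2L$. By the first bound in \eqref{a}, it lies in $B(0,4L_1)\subset B$.

Take a smooth $\zeta=\zeta(y_3)\in[0,1]$, equal to $1$ for $y_3\le L_1$ and to $0$ for $y_3\ge2L_1$, with $|\zeta'|\le C/L$. Since $\int\omega\cdot\nabla(g\zeta)=0$,
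\[
\int\omega_3f=-\int(\omega_h-a\omega_3)\cdot\nabla_hg\;\zeta-\int\omega_3\,g\,\zeta' .
\]
By \eqref{a} and (b), the first integral on the right is bounded by $Cr\|\nabla f\|_\infty(\delta\Gamma L+Mr^2L)$. In the second, write $\omega_3=\partial_1(u_2-U_2)-\partial_2(u_1-U_1)$ and integrate by parts. By (c), it is bounded by $CL^{-1}\,r\|\nabla f\|_\infty\,VL^{3/2}(r^2L)^{1/2}$. This proves \eqref{transport}.

Write $\alpha_r=\int k_r\cdot(\omega_h-a\omega_3)+\int\omega_3\,k_r\cdot a$. Since $|\nabla(k_r\cdot a)|\le Cr^{-3}/L$, the bounds \eqref{a}, (b) and \eqref{transport} give
\begin{equation}\label{large}
|\alpha_r|\le Cr^{-2}(\delta\Gamma+Vr).
\end{equation}

\noindent\emph{Step 3: small scales.} Let $[\,\cdot\,]_r$ denote the average over $B(0,r)$. Integration along rays gives $[\,|\omega-\omega(0)|\,]_r\le rm$ for $r\le s_0$. Put $s=c_0|\omega(0)|/m\le s_0$, with a small absolute constant $c_0\le1$. Then
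\begin{equation}\label{near}
[\,|\omega-\omega(0)|\,]_r\le\frac rs|\omega(0)|\quad(r\le s),\qquad|\omega(0)|\le2\int\omega_3\chi_s .
\end{equation}
Everywhere $|\omega_h|\le|\omega-\omega(0)|$. On $H\cap B(0,r)$ we also have $|\omega_h|\le\mu(r)|\omega|$. Off $H$,
\[
|\omega_h|\le4M\,\frac{|\omega-\omega(0)|}{|\omega(0)|}.
\]
This is clear if $|\omega(0)|\le4M$, and otherwise it follows from $|\omega|\le2M\le\frac12|\omega(0)|$. So \eqref{near} gives, for $r\le s$,
\[
|\alpha_r|\le C[\,|\omega_h|\,]_r\le C|\omega(0)|\min\{\mu(r),r/s\}+CMr/s .
\]
Hence $\sum_{r\le s}|\alpha_r|\le C\mu^*(s)|\omega(0)|+CM$.

By \eqref{near} and (b), $|\omega(0)|\le C\Gamma s^{-2}$. By \eqref{near} and \eqref{transport}, $|\omega(0)|\le CLs^{-3}(\delta\Gamma+Vs)$. Using these for the two terms of \eqref{dL} respectively, we get
\begin{equation}\label{small}
\mu^*(s)|\omega(0)|\le Cs^{-2}(\delta\Gamma+Vs).
\end{equation}
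Finally, use \eqref{large} for the terms $r>s$ in \eqref{alpha}. Altogether $|\partial_3u_3(0)|\le Cs^{-2}(\delta\Gamma+Vs)$. Multiplying by $|\omega(0)|^2=(sm/c_0)^2$ completes the proof.
\end{proof}

\section{3D enstrophy cascade}

Let $0<\ell\le1$, and let $D=B(0,2R_0+\ell)$ be the integral domain with a collar of width $\ell$. We consider flows
\[
u(x,t)=U+v(x-Ut,t).
\]
Here $v$ is a suitable weak solution in $\Omega\times(0,T)$ with energy $\E$, the vector $U$ is constant, and $D-Ut\subset\Omega$ for $0\le t\le T$. By Galilean invariance, $u$ is suitable in $D\times(0,T)$. The setting of \cite{DG} is $\Omega=\R^3$ and $U=0$. Remark \ref{kov} explains why we allow a mean stream.

\medskip

Suppose for the moment that $u$ is regular on the support of $\phi_0$. For a cover at scale $R$, the local inward enstrophy fluxes and the local modified palinstrophies are
\[
\hat\Phi_i=\frac1{TR^3}\iint\tfrac12|\omega|^2\,u\cdot\nabla\phi_i,\qquad
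\hat P_i=\frac1{TR^3}\Bigl(\iint|\nabla\omega|^2\phi_i+\int\tfrac12|\omega(\cdot,T)|^2\psi_i\Bigr).
\]
Let $\langle\Phi\rangle_R$ and $\langle P\rangle_R$ be their means over $i=1,\dots,n$. As in \cite{DG}, define $P_0$ in the same way as $\hat P_i$, using $\psi_0$ and $R_0$, and put
\[
E_0=\frac1{TR_0^3}\iint\tfrac12|\omega|^2\phi_0^{2\rho-1},\qquad\sigma_0=\Bigl(\frac{E_0}{P_0}\Bigr)^{1/2}.
\]
We assume $P_0>0$, so that $\sigma_0$ is defined and positive. Multiplying \eqref{vort} by $\phi_i\omega$ and integrating gives
\begin{equation}\label{balance}
\hat\Phi_i=\hat P_i-\frac1{TR^3}\iint\Bigl(\tfrac12|\omega|^2(\partial_t+\Delta)\phi_i+(\omega\cdot\nabla)u\cdot\omega\,\phi_i\Bigr).
\end{equation}
By the bounds on the cut-offs and \eqref{kstar},
\begin{equation}\label{err}
\frac1n\sum_{i=1}^n|\hat\Phi_i-\hat P_i|\le K_*\Bigl(C_0\Bigl(\frac1T+\frac1{R^2}\Bigr)E_0+S_0\Bigr),
\end{equation}
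where
\[
S_0=\frac1{TR_0^3}\iint|(\omega\cdot\nabla)u\cdot\omega|\,\phi_0 .
\]

Fix a tolerance $0<\varepsilon<1$, and set
\[
\beta=\frac{c\,\varepsilon}{C_0K_*^2},
\]
where $c\le\frac1{20}$ is a small absolute constant. Thus $\beta$ does not depend on the flow. There are two assumptions.

\bigskip

\noindent\textbf{(H1) Coherence}

\medskip

\noindent There are $M>0$ and a modulus $\mu$ such that
\[
|\xi(x,t)\times\xi(y,t)|\le\mu(|x-y|)
\]
whenever $(x,t)$ and $(y,t)$ are regular points of $D\times(0,T)$, at both of which $|\nabla u|>M$ and $\omega\ne0$. Shrinking $\ell$ if necessary, we arrange that $\mu(\ell)\le\frac12$ and $\ell^3\le T$.

\medskip

As in Remark \ref{pairs}, (H1) implies \eqref{cone}, with $A=2$ and threshold $2M$, on every ball in $D$ of radius at most $\ell/2$. By Theorem \ref{reg}, $u$ is regular on $D\times(0,T]$. Define
\[
\mathcal B=\sup_{|x|\le2R_0,\ T/3\le t\le T}\int_{B(x,\ell/2)}|\omega(y,t)|\,dy,\qquad\N=(1+M)(1+\E)+\mathcal B .
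\]
The number $\mathcal B$ is finite, and it is at most the constant $B_T=\sup_t\|\omega(t)\|_{L^1}$ of \cite{DG}. If $U=0$, then \eqref{L1} with radius $\ell/2$ and $\tau=\ell^{3/2}/2$ gives $\mathcal B\le C(1+\E)$. In that case $\N$ is controlled by $M$ and the energy alone, with no assumption on the initial vorticity.

\bigskip

\noindent\textbf{(H2) Kraichnan scale}

\medskip

\noindent Let $L$ be the largest number in $(0,\ell]$ for which \eqref{dL} holds with $\delta=\beta\ell/\N$, and let $r_*=L^{3/2}/\N$. We require
\begin{equation}\label{kraich}
\sigma_0\le\beta\min\{R_0,r_*\}.
\end{equation}

\begin{thm}\label{main}
Assume (H1) and (H2). Then, for every $R$ with $\sigma_0/\beta\le R\le R_0$ and every $(K_1,K_2)$-cover at scale $R$,
\begin{equation}\label{sharp}
\frac1n\sum_{i=1}^n|\hat\Phi_i-\hat P_i|\le\varepsilon\langle P\rangle_R .
\end{equation}
In particular,
\begin{equation}\label{cascade}
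\frac{1-\varepsilon}{K_*}P_0\le\langle\Phi\rangle_R\le(1+\varepsilon)K_*P_0 .
\end{equation}
\end{thm}

\begin{proof}
Fix $t\in[T/3,T)$ and $x$ with $\psi_0(x)>0$. Apply Lemma \ref{flux}(i) to $v$ at $(x-Ut,t)$, with radius $\ell/2$ and $\tau=\ell^{3/2}/2$. This is allowed because $\tau^2\le T/4$. We have $\mathcal L\le C(1+M)(1+\E)$, so
\[
\int_{B(x,s)}|\omega(\cdot,t)|\le\Gamma s\quad(s\le\ell/2),\qquad\Gamma=C\N/\ell .
\]
Proposition \ref{point} applies with this $\Gamma$, with $V=1/r_*$, and with $s_0=\sigma_0\psi_0(x)^{1-\rho}\le\beta L$. Since $\delta\Gamma+Vs_0\le C\beta$, it gives
\[
|(\omega\cdot\nabla)u\cdot\omega|(x,t)\le C\beta\,m^2 .
\]

By \eqref{cut}, the function $\psi_0^{1-\rho}$ is Lipschitz with constant $(1-\rho)C_0/R_0$. Hence, on $B(x,s_0)$,
\[
\psi_0\ge\bigl(1-(1-\rho)C_0\beta\bigr)^{1/(1-\rho)}\psi_0(x)\ge\tfrac12\psi_0(x).
\]
With $\mathcal M$ the Hardy--Littlewood maximal operator, it follows that
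\[
\psi_0(x)^{1/2}m\le\sigma_0^{-1}\psi_0(x)^{\rho-1/2}|\omega(x,t)|+\sqrt2\,\mathcal M\bigl(\psi_0^{1/2}|\nabla\omega|\bigr)(x).
\]
The operator $\mathcal M$ is bounded on $L^2$. So at each time
\[
\int|(\omega\cdot\nabla)u\cdot\omega|\,\psi_0\le C\beta\Bigl(\int|\nabla\omega|^2\psi_0+\frac1{\sigma_0^2}\int|\omega|^2\psi_0^{2\rho-1}\Bigr).
\]
Multiply by $\eta$, use $\eta\le\eta^{2\rho-1}$, and integrate in time. We obtain
\[
S_0\le C\beta(P_0+E_0/\sigma_0^2)\le C\beta P_0 .
\]
Both $R^2$ and $T\ge\ell^3\ge r_*^2$ are at least $\sigma_0^2/\beta^2$. The right side of \eqref{err} is therefore at most $K_*(2C_0\beta^2+C\beta)P_0$. For small $c$ this is at most $\varepsilon P_0/K_*$. Since $P_0/K_*\le\langle P\rangle_R\le K_*P_0$, both assertions follow.
\end{proof}

For H\"older coherence the collar can shrink with $R_0$, and the length $r_*$ drops out of the hypothesis.

\begin{cor}\label{holder}
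Let $0<\gamma\le\frac12$ and $\kappa=\frac{2\gamma}{3(1-\gamma)}$. Let $R_0\le1$ and $T\ge R_0^{3\kappa}$. Suppose that the inequality in (H1) holds in $B(0,2R_0+R_0^\kappa)$ with right-hand side $C_1|x-y|^\gamma$. There is $\beta_1>0$, depending only on $\beta,\gamma,C_1$ and an upper bound for $\N$, such that
\[
\sigma_0\le\beta_1R_0
\]
implies \eqref{sharp} and \eqref{cascade} for $\sigma_0/\beta\le R\le R_0$. For a suitable Leray solution on $\R^3$, the constant $\beta_1$ depends only on $\beta,\gamma,C_1,M$ and $\|u_0\|_2$.
\end{cor}

\begin{proof}
Take $\mu(s)=\min\{1,C_1s^\gamma\}$ and $\ell=\min\{1,(2C_1)^{-1/\gamma}\}R_0^\kappa$. Then (H1) holds, and $\mu^*(s)\le C_2s^\gamma$ with $C_2=C_1/(1-2^{-\gamma})$. Let $\lambda=(\delta/C_2)^{1/\gamma}$. Considering $s\le\lambda$ and $s>\lambda$ separately, we get $C_2s^\gamma\le\delta+\delta s/\lambda$. Since $(1-\gamma)/\gamma\ge1$,
\[
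L\ge\min\{\ell,\lambda/\delta\}\ge c_1\ell^{(1-\gamma)/\gamma},\qquad\text{and so}\qquad r_*\ge c_2R_0,
\]
where $c_1,c_2$ have the stated dependence. Take $\beta_1=\beta\min\{1,c_2\}$.
\end{proof}

\begin{obs}\label{compare}
For $\gamma=\frac12$ the collar has width $R_0^{2/3}$ and $T\ge R_0^2$, as in \cite{DG,Le}. Localization, modulation, the Morrey condition and the assumption that $\omega_0$ is a finite measure are all absent. Three differences should be noted. We require suitability. Our $\beta_1$ depends on the energy, rather than on $B_T$ alone. And (H1) concerns all pairs of intense points of $D$, whereas in \cite{DG,Le} one point of the pair is confined to $B(0,2R_0)$ (in \cite{Le} the other need not be intense).

If (H1) is assumed only for $x\in B(0,2R_0)$, and $\mathcal B<\infty$, then Theorem \ref{main} still holds with $r_*=\min\{L^{3/2},L\ell\}/\N$. Indeed, $u$ is regular on $B(0,2R_0)\times(0,T]$ by Theorem \ref{reg}, and on $D\times\{t\}$ for almost every $t$ by (F3). Lemma \ref{flux} is needed only at intense points $x$, where we take $e=\xi(x,t)$. In Proposition \ref{point}, Steps 1 and 2 can be omitted, because \eqref{large} and \eqref{small} follow directly from (b) and \eqref{dL} once $V$ is replaced by $V+\Gamma/L$. For $\gamma=\frac12$ this version needs either a collar of width $R_0^{1/2}$ with $T\ge R_0^{3/2}$, or the condition $\sigma_0\le\beta_1R_0^{4/3}$. We do not claim that these exponents, or $\kappa$, are optimal.
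\end{obs}

Next we give up continuity of the direction altogether, and use a threshold on $\omega$ in place of $\nabla u$. The length $r_*$ now comes from a compactness argument and is not explicit.

\begin{thm}\label{conecascade}
Let $3\ell^2\le T$, $A\ge1$ and $M>0$. Suppose that for every $t\in(0,T)$ and every ball of radius $\ell$ in $\Omega$ there is a unit vector $e$ such that
\[
|\curl v|\le A\,|e\cdot\curl v|+M
\]
at the regular points of that ball at time $t$. Then there is $r_*=r_*(\E,A,M,\ell)>0$ such that \eqref{kraich} implies \eqref{sharp} and \eqref{cascade} for $\sigma_0/\beta\le R\le R_0$.
\end{thm}

\begin{proof}
For $|x|\le2R_0$ and $T/3\le t\le T$, apply Theorem \ref{reg}, rescaled, to $v$ in $Q((x-Ut,t),\ell)$. It shows that $u$ is regular at $(x,t)$, with $|\nabla u(x,t)|\le\Lambda=\Lambda(\E,A,M,\ell)$. Let $r_*=\min\{\ell,\Lambda^{-1/2}\}$. Then $S_0\le2\Lambda E_0\le2\beta^2P_0$ and $T\ge\sigma_0^2/\beta^2$. We conclude from \eqref{err} as before.
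\end{proof}

Locality of the flux follows as in \cite{DG}. Let $\langle\Psi\rangle_R=R^3\langle\Phi\rangle_R$ be the mean flux without the normalization per unit mass.

\begin{thm}
Under the hypotheses of Theorem \ref{main}, or those of Theorem \ref{conecascade} together with \eqref{kraich}, and with $\varepsilon=\frac12$, all scales $r,R\in[\sigma_0/\beta,R_0]$ satisfy
\[
\frac1{3K_*^2}\Bigl(\frac rR\Bigr)^3\le\frac{\langle\Psi\rangle_r}{\langle\Psi\rangle_R}\le3K_*^2\Bigl(\frac rR\Bigr)^3 .
\]
\end{thm}

\begin{proof}
Divide the bounds \eqref{cascade} at the two scales.
\end{proof}

We close with three examples concerning the hypotheses.

\begin{obs}[The hypotheses can be met]\label{kov}
The flux at scale $R_0$ is at most $C_0\|u\|_\infty E_0/R_0$. A wide inertial range therefore requires the fluid to cross the domain quickly. This is why it matters that our constants do not depend on $U$. Consider Kovasznay's steady flow behind a grid \cite{Ko},
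\[
u=(k^2-1)e_1+\epsilon\,e^{-x_1}\bigl(\cos kx_2,\ k^{-1}\sin kx_2,\ 0\bigr),\qquad k\ge2 .
\]
Its vorticity is $\epsilon(k-k^{-1})e^{-x_1}\sin kx_2\,e_3$, so $\mu=0$. Fix $R_0,T,\ell$ and $M=1$. Take $U=(k^2-1)e_1$, a large ball $\Omega$, and $\epsilon$ so small that $\E,\mathcal B\le1$. Then $r_*$ is bounded below independently of $k$ in both theorems, while $\sigma_0=O(1/k)$. So both theorems apply, with arbitrarily wide inertial ranges.
\end{obs}

\begin{obs}[The length $r_*$ is needed]
The Burgers vortex layer
\[
u=\Bigl(-ax_1,\ \int_0^{x_1}e^{-as^2/2}\,ds,\ ax_3\Bigr)
\]
is a steady solution with $\omega=e^{-ax_1^2/2}e_3$. Here $\mu=0$, and $\sigma_0=O(a^{-1/2})$ as $a\to\infty$. But the flux density is $-(u\cdot\nabla)\omega\cdot\omega=-a^2x_1^2|\omega|^2$, so no local flux is positive. Hence \eqref{kraich} cannot be reduced to $\sigma_0\le\beta R_0$ with $\beta$ independent of the flow.
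\end{obs}

\begin{obs}[Coherence is needed]
In the class of flows considered here, Corollary \ref{holder} fails if the coherence assumption is deleted. Take first $R_0=T=1$ and $t_0=\frac56$. Let $b(x_h,t)$ be a multiple of $\nabla^\perp$ of the planar heat kernel at time $t+1$; every such multiple solves the 2D NSE. If $\theta(x_h,t)$ solves $\partial_t\theta+b\cdot\nabla\theta=\Delta\theta$ with Schwartz data, then $w=(b,\theta)$ solves the 3D NSE. Put $u=\lambda e_1+w(x-\lambda(t-t_0)e_1,t)$, and use the one-element cover $\{\psi_0\}$.

As $\lambda\to\infty$, the quantities $\lambda E_0$, $\lambda P_0$ and, by \eqref{balance}, $\lambda\langle\Phi\rangle_1$ converge to weighted integrals over $\R^2$ at time $t_0$. Each limit is a term independent of $\theta$ plus a quadratic form in $\theta(t_0)$ that is continuous on $H^2$. With $W(x_2)=\iint\psi_0\,dx_1\,dx_3$, the form for the flux is
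\[
\int_{\R^2}\Bigl(|\nabla^2\theta|^2W-\tfrac12|\nabla\theta|^2W''+(\nabla\theta\cdot\nabla)b\cdot\nabla\theta\;W\Bigr).
\]
Let $\theta_*$ be a wave packet of large frequency $k$. Place it near a point of the unit disc where the strain of $b(t_0)$ is nonzero, with its wave vector along the compressing direction. After multiplying $b$ by a large constant, the form is negative at $\theta_*$. The attainable states $\theta(t_0)$ are dense in $H^2$, by backward uniqueness for the adjoint equation. Take for $\theta(t_0)$ a large multiple of a close approximation of $\theta_*$, and then take $\lambda$ large. This gives $\sigma_0=O(1/k)$ and $\langle\Phi\rangle_1<0$.

Finally, rescale this flow and the cut-offs to a small $R_0$, with $T=R_0^2$. The ratio $\sigma_0/R_0$ and the sign of the flux do not change. Since $w$ decays rapidly in $x_h$, the energy and the $L^1$ norm of the vorticity on $\Omega=B(0,2R_0^\kappa)$ tend to zero with $R_0$. So $\N$ stays bounded while $\sigma_0/R_0$ is as small as we please, and \eqref{cascade} fails.
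\end{obs}

\end{document}
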